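\documentclass[a4paper]{amsart}

\usepackage{amsmath, amsfonts, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newtheorem*{split_theorem}{Splitting Theorem}
\newtheorem*{lam_theorem}{Lamination Theorem}
\newtheorem*{rig_theorem}{Rigidity Theorem}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}

\theoremstyle{remark}
\newtheorem{example}{Example}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\PSL}{PSL(2, \bR)}
\newcommand{\Homeo}{\mathrm{Homeo}^+}
\newcommand{\rel}{\rightsquigarrow}

\title{M\"obius-like groups, laminations, and splittings}
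\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a finitely generated minimal group of orientation-preserving circle homeomorphisms, whose nontrivial elements have at most three fixed points, is either conjugate into $\PSL$ or splits over an abelian subgroup. This proves a conjecture of Bonatti for finitely generated groups, with HNN extensions counted as splittings; we show that both provisos are necessary. Consequently, the fundamental group of a closed hyperbolic 3-manifold has no faithful rotationless M\"obius-like action on the circle, which proves a conjecture of Frankel.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Background and motivation}
Call a subgroup of $\Homeo(S^1)$ \emph{M\"obius-like} if its elements are individually conjugate into $\PSL$, and \emph{rotationless} if each of them has a fixed point. In 1999, Kova\v{c}evi\'c showed that a M\"obius-like group need not be conjugate into $\PSL$ as a whole, even when it is finitely presented and all of its orbits are dense \cite{Kovacevic}. Her examples are free products, assembled from M\"obius groups by ping-pong.

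These groups also arise in the study of flows. Calegari showed that a quasigeodesic flow on a closed hyperbolic 3-manifold $M$ gives rise to a faithful action of $\pi_1(M)$ on a \emph{universal circle} \cite{Calegari}. Frankel proved that the flow has a closed orbit unless this action is rotationless and M\"obius-like, and conjectured that it is never M\"obius-like \cite{Frankel13}. He later found closed orbits by a different method \cite{Frankel18}, and Frankel--Landry showed that the flow can be deformed to a pseudo-Anosov flow \cite{Frankel_Landry}.

Those arguments depend on the flow, and they leave open whether $\pi_1(M)$ could act on a circle in the exceptional way at all. An action is \emph{hyperbolic-like} if every nontrivial element has exactly two fixed points, one attracting and one repelling.

\begin{conjecture}[Frankel, see \cite{Frankel18} and \cite{Kim_Triestino}, Conjecture 1.2]\label{conj:Frankel}
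The fundamental group of a closed hyperbolic 3-manifold has no hyperbolic-like action on the circle.
\end{conjecture}

Bonatti proposed a general explanation. We say that a group of homeomorphisms \emph{has at most $N$ fixed points} if each of its nontrivial elements does, and that it is \emph{minimal} if all of its orbits are dense.

\begin{conjecture}[Bonatti, see \cite{Carnevale_thesis}, Conjecture 1.12 and \cite{Kim_Triestino}, Conjecture 1.1]\label{conj:Bonatti}
A minimal subgroup of $\Homeo(S^1)$ with at most two fixed points is either conjugate into $\PSL$ or an amalgamated product over an abelian subgroup.
\end{conjecture}

There has been partial progress. Bonatti--Carnevale--Triestino showed that non-elementary hyperbolic-like groups are locally discrete \cite{BCT}. Kim--Triestino showed that two distinct non-cyclic point stabilizers in a hyperbolic-like group generate their free product \cite{Kim_Triestino}. Carnevale developed Kova\v{c}evi\'c's examples into a general construction of amalgamated products of circle actions \cite{Carnevale_amalgam}. Our paper settles both conjectures.

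\subsection{Statement of results}
A group \emph{splits} over a subgroup $C$ if it is an HNN extension over $C$, or an amalgamated product over $C$ in which $C$ is proper in both factors. Our first main result is the following.

\begin{split_theorem}
Let $G < \Homeo(S^1)$ be a finitely generated group with at most three fixed points and no finite orbit. Then $G$ is semiconjugate into $\PSL$ or splits over an abelian subgroup.
\end{split_theorem}

For minimal groups a semiconjugacy is a conjugacy. So the theorem proves Conjecture~\ref{conj:Bonatti}, with three fixed points in place of two, provided that $G$ is finitely generated and HNN extensions are allowed. In Section~\ref{sec:Examples} we show that the number three cannot be raised, and that the conjecture is false without either proviso.

The main step holds for arbitrary groups. A \emph{lamination} of the circle is a nonempty closed family of pairwise unlinked chords (see Section~\ref{sec:Actions}).

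\begin{lam_theorem}
Let $G < \Homeo(S^1)$ be a minimal group with at most three fixed points. Then $G$ is conjugate into $\PSL$ or preserves a lamination.
\end{lam_theorem}

Fundamental groups of closed hyperbolic manifolds of dimension at least three have no abelian splittings, and this leads to our last main result.

\begin{rig_theorem}
Let $M$ be a closed hyperbolic manifold of dimension at least three. A faithful action of $\pi_1(M)$ on the circle with at most three fixed points is semiconjugate to a faithful representation with dense image in $\PSL$. In particular, some element has no periodic points. If the action is M\"obius-like then it is conjugate into $\PSL$.
\end{rig_theorem}

This contains Conjecture~\ref{conj:Frankel}. It shows that the exceptional case in the M\"obius-like Theorem of \cite{Frankel13} is ruled out by the group alone. The conjecture of that paper follows, as does a new proof that quasigeodesic flows have closed orbits (Corollary~\ref{cor:Flows}).

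\subsection{Future directions}
Behind Conjecture~\ref{conj:Bonatti} lies the expectation that exotic actions are built by Kova\v{c}evi\'c's surgery. We do not prove this. For finitely generated groups our argument produces either a locally finite invariant lamination or an action on an $\bR$-tree, and only in the first case is the splitting visible on the circle. It would be interesting to know whether the first case can always be arranged when the group is not M\"obius.

\section{Groups acting on the circle}\label{sec:Actions}
\subsection{Arcs, chords, and semiconjugacy}
We take $S^1 = \bR/\bZ$ with its usual metric, and all actions on the circle preserve orientation. An \emph{arc} is an open interval with distinct endpoints, and $(x, y)$ denotes the positively oriented arc from $x$ to $y$.

A \emph{chord} is an unordered pair of distinct points, and its \emph{size} is the distance between them. Two chords are \emph{linked} if their four endpoints are distinct and alternate around the circle. A \emph{lamination} is a nonempty closed subset of the space of chords whose elements, called \emph{leaves}, are pairwise unlinked. Linking is an open condition, so if a chord is linked with none of its $G$-translates then its orbit closure is a $G$-invariant lamination.

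A homeomorphism $g$ \emph{traps} a closed interval $I$ if $g(I)$ lies in the interior of $I$.

\begin{lemma}\label{lem:Trap}
A homeomorphism of the circle that traps two disjoint closed intervals is nontrivial and has at least four fixed points.
\end{lemma}
\begin{proof}
Its inverse traps the closures of the two complementary arcs, so each of the four intervals has a fixed point in its interior.
\end{proof}

A \emph{semiconjugacy} from $G$ to a representation $\rho: G \to \Homeo(S^1)$ is a continuous monotone map $\pi$ of degree one with $\pi g = \rho(g) \pi$ for all $g \in G$. Each fixed point of $\rho(g)$ has a fixed point of $g$ above it. Hence if $G$ has at most $N$ fixed points then $\rho$ is faithful and $\rho(G)$ has at most $N$ fixed points. If $G$ is minimal then $\pi$ is a homeomorphism. Every group without a finite orbit is semiconjugate to a minimal one (see \cite{Ghys}, Section 5).

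We will also use the familiar fact that a subgroup of $\PSL$ that is not virtually solvable is either discrete or dense.

\subsection{Three classification theorems}
A subgroup of $\Homeo(S^1)$ is a \emph{convergence group} if every sequence in it has a subsequence $(g_n)$ of one of the following two kinds. Either $g_n$ converges uniformly to a homeomorphism, or there are points $x, y$ such that $g_n \to y$ locally uniformly away from $x$ and $g_n^{-1} \to x$ locally uniformly away from $y$.

\begin{theorem}[Tukia, Gabai, Casson--Jungreis, Hinkkanen]\label{thm:Convergence}
Every convergence group in $\Homeo(S^1)$ is conjugate into $\PSL$.
\end{theorem}

The discrete case is in \cite{Tukia}, \cite{Gabai}, \cite{Casson_Jungreis} and the nondiscrete case is in \cite{Hinkkanen}.

\begin{theorem}[H\"older, Solodov, Carnevale]\label{thm:Line}
Let $H < \Homeo(\bR)$ be a nonabelian group with at most two fixed points. Then $H$ does not act freely, and a continuous monotone surjection of $\bR$ semiconjugates $H$ to a faithful affine action.
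\end{theorem}

See \cite{Ghys}, Section 6 for groups with at most one fixed point and \cite{Carnevale_line} for the general case.

\begin{theorem}[Rips, Sela \cite{Sela}, Guirardel \cite{Guirardel}]\label{thm:Rips}
Let $G$ be a finitely generated group acting by isometries on an $\bR$-tree with no global fixed point, and suppose that no nontrivial element fixes a nondegenerate segment pointwise. Then $G$ preserves a line or splits over a cyclic (possibly trivial) subgroup.
\end{theorem}

This is the corollary to the Main Theorem of \cite{Guirardel}, applied to the minimal invariant subtree. The abelian subgroups in the Splitting Theorem come either from here or from the next lemma.

\begin{lemma}\label{lem:Abelian}
Let $H < \Homeo(S^1)$ have at most three fixed points. If $H$ fixes two distinct points then it is abelian.
\end{lemma}
\begin{proof}
Let $I_1, I_2$ be the complementary arcs. The group acts faithfully on each, and a nontrivial element has at most one fixed point in $I_1 \cup I_2$. Suppose that $H$ contains a nontrivial commutator $c$, and apply Theorem~\ref{thm:Line} to both arcs. Some nontrivial $h$ has a fixed point $x \in I_1$, and therefore none in $I_2$. In the affine action associated with $I_2$, both $h$ and $c$ are translations. So they commute, and $c$ fixes $x$. But in the affine action associated with $I_1$ the element $c$ is a nontrivial translation, so it fixes no point of $I_1$.
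\end{proof}

\section{Main results}\label{sec:Main}
Here we deduce the Splitting and Rigidity Theorems from the Lamination Theorem, which is proved in Sections~\ref{sec:Crossing} and \ref{sec:Limits}, and from the following statement, which is proved in Section~\ref{sec:Trees}.

\begin{theorem}\label{thm:Tree}
Let $G < \Homeo(S^1)$ be a finitely generated minimal group with at most three fixed points that preserves a lamination. Then $G$ acts with no global fixed point either
\begin{enumerate}
	\item on a simplicial tree, without inversions and with abelian edge stabilizers, or
	\item by isometries on an $\bR$-tree, in such a way that no nontrivial element fixes a nondegenerate segment pointwise.
\end{enumerate}
\end{theorem}

\subsection{Splittings}
\begin{proof}[Proof of the Splitting Theorem]
After a semiconjugacy we may assume that $G$ is minimal. Suppose that it is not conjugate into $\PSL$. By the Lamination Theorem it preserves a lamination, so Theorem~\ref{thm:Tree} applies. In case (1), $G$ splits over an edge stabilizer by Bass--Serre theory \cite{Serre}.

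In case (2) we are done by Theorem~\ref{thm:Rips} unless $G$ preserves a line. It then embeds in the isometry group of the line, so it is solvable and preserves a probability measure on the circle. By minimality this measure has full support and no atoms. Hence $G$ is conjugate to a group of rotations, contrary to our assumption.
\end{proof}

\subsection{Hyperbolic manifolds}
\begin{proof}[Proof of the Rigidity Theorem]
Let $n = \dim M$ and $G = \pi_1(M)$. There is no finite orbit. Otherwise a subgroup of finite index would fix a point and act on its complement with at most two fixed points, and would be solvable by Theorem~\ref{thm:Line}.

Suppose that $G$ splits over an abelian subgroup $C$, which is necessarily cyclic. The vertex groups have infinite index, so they are fundamental groups of noncompact aspherical $n$-manifolds and have no homology in degree $n$. With coefficients in $\bZ/2$, the Mayer--Vietoris sequence then embeds $H_n(G) \neq 0$ in $H_{n-1}(C) = 0$, which is absurd.

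By the Splitting Theorem, the action is semiconjugate to a faithful representation $\rho$ into $\PSL$. The image is not discrete, since $H_n(G; \bZ/2) \neq 0$, so it is dense and contains an elliptic element $\rho(g)$. As $G$ is torsion-free, $\rho(g)$ has no periodic points, and so neither does $g$. If the action is M\"obius-like then $g$ is conjugate to an irrational rotation. The action is then minimal, and the semiconjugacy is a conjugacy.
\end{proof}

\subsection{Closed orbits}
\begin{corollary}\label{cor:Flows}
Given a quasigeodesic flow on a closed orientable hyperbolic 3-manifold $M$, some nontrivial $g \in \pi_1(M)$ has at least four fixed points on the universal circle $S_u$. In particular the action on $S_u$ is not M\"obius-like, and the flow has a closed orbit in the free homotopy class of $g$.
\end{corollary}
\begin{proof}
The action on $S_u$ is faithful \cite{Calegari}. If it had at most three fixed points then some $h \in \pi_1(M)$ would have no periodic points, and hence a unique minimal set in $S_u$. But there is a continuous equivariant surjection $S_u \to \partial \bH^3$ \cite{Frankel15}, and the preimages of the two fixed points of $h$ are disjoint nonempty closed invariant sets. This proves the first statement. An element with more than two fixed points on $S_u$ is represented by a closed orbit by \cite{Frankel13}, Theorem 3.4.
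\end{proof}

The existence of closed orbits is the main theorem of \cite{Frankel18}. Neither that paper nor \cite{Frankel_Landry} is used here.

\section{Crossing chords}\label{sec:Crossing}
We will use the absence of invariant laminations only through the following proposition. It says that any chord can be moved across any other, in a prescribed direction.

\begin{proposition}\label{prop:Crossing}
Let $G < \Homeo(S^1)$ be a minimal group that preserves no lamination. Given an arc $A$ and distinct points $y, y'$, there is an element $g \in G$ with $g(y) \in A$ and $g(y') \notin \overline{A}$.
\end{proposition}
\begin{proof}
For distinct points $x, x'$, write $x \rel x'$ if every translate of $A$ that contains $x$ has $x'$ in its closure. This relation is $G$-invariant and closed among pairs of distinct points. It also has an exchange property:
\begin{quote}
if $x \rel x'$ and $w \rel w'$, and the chords $\{x, x'\}$ and $\{w, w'\}$ are linked, then $x \rel w'$ and $w \rel x'$.
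\end{quote}
Indeed, a translate $A'$ containing $x$ has $x'$ in its closure, so it contains one of the two arcs between $x$ and $x'$. It therefore contains $w$ or $w'$, and in both cases $w' \in \overline{A'}$. The second conclusion is symmetric.

Suppose that $y \rel y'$, and write $A = (a, b)$. We will obtain a contradiction by finding a chord that is linked with none of its translates.

{\bf Case 1: there is a pair $x_0 \rel x_0'$ with $x_0 \notin \overline{A}$ and $x_0' \in A$.}
Among all pairs $x \rel x'$ with $x \in [x_0, a]$ and $x' \in [x_0', b]$, choose one that maximizes the total length of $[x_0, x]$ and $[x_0', x']$. Suppose that $\{x, x'\}$ is linked with its image under $g$. After replacing $g$ by $g^{-1}$ if necessary, the points $w = g(x)$ and $w' = g(x')$ lie in $(x, x')$ and $(x', x)$ respectively. If $w \in (x, a]$ then the pair $w \rel x'$ contradicts our choice. Otherwise $w \in A$, so $w'$ lies in $\overline{A} \cap (x', x) = (x', b]$, and the pair $x \rel w'$ contradicts our choice.

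{\bf Case 2: there is no such pair.}
By invariance, the relation $\rel$ is then symmetric. By minimality we may assume that $y \in A$, and hence $y' \in \overline{A}$. Choose a longest interval $[x, x'] \subset \overline{A}$ that contains $y$ and $y'$ and satisfies $x \rel x'$. Suppose that a translate $\{w, w'\}$ of $\{x, x'\}$ is linked with it, with $w \in (x, x')$. Then $w \in A$, so $w' \in \overline{A} \setminus [x, x']$. By symmetry and exchange we have both $x \rel w'$ and $x' \rel w'$, and one of these gives a longer interval.
\end{proof}

\section{Limits of group elements}\label{sec:Limits}
In this section we prove the Lamination Theorem. Throughout, $G$ is a minimal group with at most three fixed points that preserves no lamination. By Theorem~\ref{thm:Convergence}, it is enough to show that $G$ is a convergence group.

\subsection{The enveloping semigroup}
Let $\widetilde{G}$ be the group of all lifts of elements of $G$ to $\bR$, and let $\cE$ be its closure among maps $\bR \to \bR$ in the topology of pointwise convergence. This is a lifted form of Ellis' enveloping semigroup. Its elements are nondecreasing and commute with integer translations, but may be discontinuous.

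We need three standard properties. First, each $f \in \cE$ is the limit of a \emph{sequence} in $\widetilde{G}$, since by monotonicity it suffices to arrange convergence on a countable dense set containing the discontinuities of $f$. Second, a sequence in $\cE$ that is bounded at one point has a convergent subsequence, by Helly's selection theorem. Third, $\cE$ is closed under composition: we have $gf \in \cE$ for $g \in \widetilde{G}$ by continuity of $g$, and $g_n f \to f' f$ whenever $g_n \to f'$.

A \emph{flat} of $f \in \cE$ is a maximal nonempty open interval $A$ on which $f$ is constant, and we write $f(A)$ for the value. A flat has length at most one, and is \emph{proper} if its length is less than one.

\begin{lemma}\label{lem:NoFlats}
If no element of $\cE$ has a proper flat then $G$ is a convergence group.
\end{lemma}
\begin{proof}
Given a sequence in $G$, choose lifts $g_n$ with $g_n(0) \in [0, 1)$ and pass to a subsequence so that $g_n \to f$ and $g_n^{-1} \to f'$. If $f$ is discontinuous at $x$ then $(f(x^-), f(x^+))$ is a flat of $f'$, with value $x$. It has length one, so $f$ is constant on $(x, x + 1)$, and the subsequence is of the second kind. If $f$ is continuous then it has no flat of length one, and hence no flat at all. It is then a homeomorphism and the convergence is uniform.
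\end{proof}

For the rest of the section we assume that some $f_0 \in \cE$ has a proper flat $A_0$, and work towards a contradiction.

\subsection{Collapsed pairs}
\begin{definition}
A \emph{pair} $(A, B)$ consists of intervals $A = (a, b)$ and $B = (c, d)$ in $\bR$ with
\[ a < b \leq c < d \leq a + 1. \]
An element $f \in \cE$ \emph{collapses} the pair if it is constant on $A$ and on $B$, and
\[ f(A) < f(B) < f(A) + 1. \]
A pair is \emph{collapsible} if some element of $\cE$ collapses it.
\end{definition}

\begin{lemma}\label{lem:Position}
A collapsible pair $(A, B)$ is collapsed by some $h \in \cE$ with
\[ h(A) \in A \quad \text{and} \quad h(B) \in (b, a + 1) \setminus B. \]
In particular, $B \neq (b, a + 1)$.
\end{lemma}
\begin{proof}
Let $f$ collapse the pair. By Proposition~\ref{prop:Crossing} there is a $k \in \widetilde{G}$ such that $h = kf$ has $h(A) \in A$ and $h(B) \notin \overline{A} + \bZ$. Then $h(B) \in (b, a + 1)$. If $h(B)$ were in $B$ then elements of $\widetilde{G}$ close to $h$ would trap a closed interval in $A$ and another in $B$, contradicting Lemma~\ref{lem:Trap}.
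\end{proof}

\begin{lemma}\label{lem:Hyperbolic}
Suppose that $u \in \widetilde{G}$ traps a closed interval $I$ of length less than one. Then $u$ has fixed points $p \in I$ and $q \in (p, p + 1)$ such that $u(x) < x$ on $(p, q)$ and $u(x) > x$ on $(q, p + 1)$.
\end{lemma}
\begin{proof}
The function $u(x) - x$ takes both signs, so it has two or three zeros modulo $\bZ$. If it has two then we are done. If it has three then one is attracting, one is repelling, and one is attracting from one side only. Let $A = (a, b)$ be the basin of an attracting fixed point, whose endpoints are fixed points of the other two types. The limit of $u^j$ as $j \to \infty$ collapses the pair formed by $A$ and $(b, a + 1)$, contradicting Lemma~\ref{lem:Position}.
\end{proof}

\begin{lemma}\label{lem:Expansive}
There is a constant $\delta > 0$ such that any two distinct points of $S^1$ can be moved at least $\delta$ apart by an element of $G$.
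\end{lemma}
\begin{proof}
By minimality there is a $k \in \widetilde{G}$ with $kf_0(A_0) \in A_0$. An element of $\widetilde{G}$ close to $kf_0$ traps an interval in $A_0$, so it projects to an element $w \in G$ with exactly two fixed points. Let $J$ be an arc between them and let $D \subset J$ be a compact set meeting every orbit of $w$ in $J$. Given $y \neq y'$, Proposition~\ref{prop:Crossing} lets us move $y$ into $J$ and $y'$ outside of $J$, and a power of $w$ then moves $y$ into $D$. Take $\delta$ to be the distance from $D$ to $S^1 \setminus J$.
\end{proof}

\begin{lemma}\label{lem:Maximal}
There is a collapsible pair that is maximal with respect to inclusion.
\end{lemma}
\begin{proof}
We first find one collapsible pair. Write $A_0 = (a_0, b_0)$. Since $A_0$ is a flat, $f_0(x) \in f_0(A_0) + \bZ$ only when $x \in \overline{A_0} + \bZ$. Choose a point $x \in (b_0, a_0 + 1)$ at which $f_0$ is continuous. By Proposition~\ref{prop:Crossing} there is a $k \in \widetilde{G}$ with
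\[ kf_0(x) \in A_0 + \bZ \quad \text{and} \quad kf_0(A_0) \notin \overline{A_0} + \bZ. \]
Then $f_0 k f_0$ is constant on $A_0$ and on a small interval $B_0$ around $x$, and the two values differ modulo $\bZ$. So it collapses $(A_0, B_0)$.

Now take collapsible pairs $(A_n, B_n)$ containing $(A_0, B_0)$ whose total lengths approach the supremum among such pairs. By Lemma~\ref{lem:Expansive}, $(A_n, B_n)$ is collapsed by some $f_n$ with
\[ f_n(A_n) \in [0, 1) \quad \text{and} \quad \delta \leq f_n(B_n) - f_n(A_n) \leq 1 - \delta. \]
After passing to a subsequence, the intervals and the maps converge. The limiting map collapses the limiting pair, which realizes the supremum and is therefore maximal.
\end{proof}

\subsection{Enlarging a maximal pair}
The idea is to make $A$ attracting, and to stop the resulting dynamics just before the image of $B$ falls into $A$. At that moment, the points between $A$ and $B$ have been pressed against the image of $B$.

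\begin{proof}[Proof of the Lamination Theorem]
Let $A = (a, b)$ and $B = (c, d)$ form a maximal collapsible pair. If $f$ is any element of $\cE$ that collapses it then maximality gives
\begin{equation}\label{eq:Max}
\begin{aligned}
	f(A) < f(x) < f(B) \quad &\text{for } x \in (b, c), \\
	f(B) < f(x) < f(A) + 1 \quad &\text{for } x \in (d, a + 1).
\end{aligned}
\end{equation}
It follows that
\begin{equation}\label{eq:Outside}
	f(A) < f(x) < f(A) + 1 \quad \text{for all } x \in (b, a + 1).
\end{equation}

Choose $h$ as in Lemma~\ref{lem:Position} and set
\[ p = h(A) \in A, \qquad \beta = h(B) \in (b, a + 1) \setminus B. \]
We claim that for $g \in \cE$,
\begin{equation}\label{eq:Barrier}
	g(p) \in A \text{ and } g(\beta) \in (b, a + 1) \implies gh(x) \geq b \text{ for all } x \in (b, a + 1).
\end{equation}
Indeed, $hgh$ takes $A$ to $p$, and it takes $B$ into $(p, p + 1)$ by \eqref{eq:Outside} applied to $h$. So it collapses $(A, B)$, and \eqref{eq:Outside} gives $hgh(x) > p$. Hence $gh(x) \notin A$. Since $gh(x) \geq g(p) > a$, the claim follows. Note that it applies to $g = \mathrm{id}$.

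Choose $u_n \in \widetilde{G}$ converging to $h$. Each closed interval in $A$ with $p$ in its interior is trapped by $u_n$ for large $n$. After discarding finitely many terms, Lemma~\ref{lem:Hyperbolic} provides attracting fixed points $p_n \in A$ with $p_n \to p$, and repelling fixed points $q_n \in (p_n, p_n + 1)$. Conjugating by $x \mapsto -x$ and replacing $(A, B)$ by $(-A, 1 - B)$ preserves all of our hypotheses, and replaces $\beta$ and $q_n$ by $1 - \beta$ and $1 - q_n$. So after passing to a subsequence we may assume that $q_n \geq \beta$ for all $n$. In particular,
\begin{equation}\label{eq:Left}
	u_n(x) < x \quad \text{for all } x \in [b, \beta).
\end{equation}

If $b = c$ then $\beta \geq d$, since $\beta > b$ and $\beta \notin B$. For $x \in B$ we would then have $u_n(x) \to \beta > x$, contradicting \eqref{eq:Left}. So $b < c$. Choose $x_0 \in (b, c)$, with $h(x_0) = b$ if such a choice is possible, and set $z = h(x_0)$. By \eqref{eq:Barrier} and \eqref{eq:Max},
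\[ b \leq z < \beta. \]

Suppose that $q_n = \beta$ for some $n$. The limit $v$ of $u_n^j$ as $j \to \infty$ fixes $\beta$ and takes both $p$ and $z$ to $p_n$. Then $vh$ collapses $(A, B)$ and $vh(x_0) = vh(A)$, contradicting \eqref{eq:Max}.

Hence $q_n > \beta$ for all $n$, and $u_n^j(\beta)$ decreases to $p_n < b$ as $j \to \infty$. Let $j_n \geq 0$ be the largest exponent with $u_n^{j_n}(\beta) > b$, and set $v_n = u_n^{j_n}$. Since $u_n$ eventually traps every small interval centered at $p$, we have $v_n(p) \to p$. For large $n$ we can therefore apply \eqref{eq:Barrier} to $v_n$, and we obtain
\begin{equation}\label{eq:Squeeze}
	b \leq v_n(z) < v_n(\beta) \leq u_n^{-1}(b).
\end{equation}

{\bf Case 1: $z > b$.}
By the choice of $x_0$ we have $h(x) > b$ for every $x \in (b, c)$, so $u_n^{-1}(b) < x$ for large $n$. Hence $u_n^{-1}(b) \to b$. By \eqref{eq:Squeeze}, any subsequential limit $v$ of the $v_n$ satisfies $v(z) = v(\beta) = b$, while $v(p) = p$. Then $vh$ collapses $(A, B)$ and $vh(x_0) = vh(B)$, contradicting \eqref{eq:Max}.

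{\bf Case 2: $z = b$.}
We have $u_n(b) < b$ by \eqref{eq:Left}, so the first inequality in \eqref{eq:Squeeze} forces $j_n = 0$. Thus $u_n(\beta) \leq b$, and $h(\beta) \leq b$ in the limit. The opposite inequality holds by \eqref{eq:Barrier}, so $h(\beta) = b$.

Now $h^2$ takes $A$ to $p$ and $B$ to $b$, so it collapses the pair. Since $h^2(x_0) = h(b)$, \eqref{eq:Max} gives $p < h(b) < b$. Therefore $h^3$, which takes $A$ to $p$ and $B$ to $h(b)$, also collapses the pair. But $h(b) \in A$, so $h^3(x_0) = p = h^3(A)$, contradicting \eqref{eq:Max}.

We conclude that no element of $\cE$ has a proper flat. The theorem follows from Lemma~\ref{lem:NoFlats} and Theorem~\ref{thm:Convergence}.
\end{proof}

\section{Laminations and trees}\label{sec:Trees}
We turn to Theorem~\ref{thm:Tree}. Throughout this section, $G$ is a finitely generated minimal group with at most three fixed points that preserves a lamination. We picture the leaves of a lamination as disjoint geodesics in the hyperbolic disc. Whether one leaf separates two others depends only on the circular order of the endpoints, so it is preserved by $G$.

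\subsection{Minimal laminations}
\begin{lemma}
There is an invariant lamination $\Lambda$ in which the orbit of every leaf is dense.
\end{lemma}
\begin{proof}
Choose $\epsilon < 1/4$ so that each element of a finite symmetric generating set takes arcs of length less than $\epsilon$ to arcs of length less than $1/2$. We claim that every invariant lamination has a leaf of size at least $\epsilon$. If not, each leaf bounds a unique arc of length less than $\epsilon$, and $G$ permutes these arcs. They cover the circle by minimality, and any two are nested or disjoint. The maximal elements of a finite subcover then disconnect the circle, which is impossible.

The chords of size at least $\epsilon$ form a compact set, so Zorn's lemma provides an invariant lamination that is minimal under inclusion.
\end{proof}

Fix such a lamination $\Lambda$. The translates of any nonempty open subset of $\Lambda$ cover $\Lambda$. The \emph{fan} at a point $x \in S^1$ is the closed set of leaves with an endpoint at $x$. The two cases of Theorem~\ref{thm:Tree} will correspond to whether or not some fan has nonempty interior in $\Lambda$.

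\subsection{Simplicial trees}
A lamination is \emph{locally finite} if for each $\epsilon > 0$ it has finitely many leaves of size at least $\epsilon$.

\begin{lemma}\label{lem:Fans}
If some fan has nonempty interior in $\Lambda$ then $G$ preserves a locally finite lamination.
\end{lemma}
\begin{proof}
If one leaf is isolated then they all are, and $\Lambda$ itself is locally finite. So assume that no leaf is isolated. Every leaf lies in the interior of a fan, and this fan is unique. We call its base point the \emph{apex} of the leaf. The apex is a locally constant equivariant function on $\Lambda$, and it takes more than one value because $G$ fixes no point.

For each apex $\alpha$, let $K_\alpha$ be the set of endpoints of leaves with apex $\alpha$. This is closed and has no isolated points, except possibly $\alpha$. We claim that for $\alpha \neq \alpha'$, a chord $\{x_1, x_2\} \subset K_\alpha$ is never linked with a chord $\{x_1', x_2'\} \subset K_{\alpha'}$. If it were, we could perturb the endpoints other than the apexes so as to make the sets $\{x_1, \alpha, x_2\}$ and $\{x_1', \alpha', x_2'\}$ disjoint. Join $x_1$ to $x_2$ through $\alpha$ by one or two leaves with apex $\alpha$, and join $x_1'$ to $x_2'$ through $\alpha'$ in the same way. These are disjoint paths in the closed disc with linked endpoints, a contradiction.

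In particular $K_\alpha \neq S^1$. Consider the chords that bound components of $S^1 \setminus K_\alpha$, as $\alpha$ ranges over all apexes. They form a nonempty invariant family and are pairwise unlinked. If $K_\alpha$ contributes a chord of size at least $\epsilon$ then some leaf with apex $\alpha$ has size at least $\epsilon/2$. By compactness this happens for finitely many $\alpha$, each of which contributes finitely many such chords. So the family is a locally finite lamination.
\end{proof}

\begin{proposition}\label{prop:Simplicial}
If some fan has nonempty interior then $G$ has an action as in Theorem~\ref{thm:Tree}(1).
\end{proposition}
\begin{proof}
A locally finite invariant lamination has a dual tree, with a vertex for each complementary region and an edge for each leaf. We let $G$ act on its barycentric subdivision. An edge stabilizer preserves a leaf and one of its sides, so it fixes two points of the circle and is abelian by Lemma~\ref{lem:Abelian}.

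No leaf is invariant, since $G$ has no finite orbit. If a region were invariant then the disjoint arcs cut off by its boundary leaves would form a nonempty proper invariant open subset of the circle. So there is no global fixed point.
\end{proof}

\subsection{Real trees}
Assume from now on that every fan is nowhere dense in $\Lambda$. In particular, no leaf is isolated.

For leaves $\ell$ and $m$, let $(\ell, m)$ be the set of leaves that separate them and let $[\ell, m] = (\ell, m) \cup \{\ell, m\}$. The first set is open in $\Lambda$. The second consists of the leaves that meet a geodesic segment from $\ell$ to $m$, so it is compact and linearly ordered. By an \emph{interval} we mean an order-convex subset of some $[\ell, m]$. The intersection of two intervals is an interval.

Fix a leaf $\ell_0$ and a sequence of distinct leaves $m_n$ converging to it monotonically from one side. The intervals $U_n = (\ell_0, m_n)$ are nonempty and open, and each neighborhood of $\ell_0$ contains all but finitely many of them.

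\begin{lemma}\label{lem:NoSqueeze}
If $(\ell, m) \neq \emptyset$ then $[\ell, m]$ lies in a translate of $U_n$ for only finitely many $n$.
\end{lemma}
\begin{proof}
Let $W$ be the set of leaves in $(\ell, m)$ that share no endpoint with $\ell$ or $m$. This is open, and it is nonempty because fans are nowhere dense. It follows that $\ell$ and $m$ have no common endpoint. Let $I_1$ and $I_2$ be the two disjoint closed intervals of the circle that lie between $\ell$ and $m$. Each leaf in $W$ joins the interior of $I_1$ to the interior of $I_2$.

Choose $k \in G$ with $k\ell_0 \in W$, and suppose that $g_n[\ell, m] \subset U_n$ for infinitely many $n$. Then $kg_n\ell$ and $kg_n m$ both converge to $k\ell_0$, so the intervals $kg_n(I_1)$ and $kg_n(I_2)$ shrink to the two endpoints of $k\ell_0$, in some order. For large $n$ the element $(kg_n)^2$ therefore traps both $I_1$ and $I_2$, contradicting Lemma~\ref{lem:Trap}.
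\end{proof}

Levitt showed that non-nesting actions of finitely presented groups on $\bR$-trees give rise to isometric ones \cite{Levitt}. Here Lemma~\ref{lem:NoSqueeze} allows us to do without finite presentation, by imitating the construction of Haar measure.

\begin{construction}
For an interval $I$, let $\nu_n(I)$ be the least number of translates of $U_n$ needed to cover $I$. This is finite because $I$ is relatively compact. If finitely many translates of $U_1$, say $r$, cover $I$, then $\nu_n(I) \leq r \nu_n(U_1)$ for all $n$. So after fixing a nonprincipal ultrafilter $\omega$ we can define the \emph{length}
\[ \lambda(I) = \lim_\omega \frac{\nu_n(I)}{\nu_n(U_1)} \in [0, \infty). \]
It is $G$-invariant and monotone under inclusion.
\end{construction}

\begin{lemma}\label{lem:Length}
The length $\lambda$ is finitely additive on intervals, vanishes on single leaves, and is positive on each nonempty $(\ell, m)$. In addition, $\lambda(U_n) \to 0$.
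\end{lemma}
\begin{proof}
We first show that $\nu_n(U_1) \to \infty$. Given $r$, choose leaves $\ell_1, \dots, \ell_{r+1}$ in order in $U_1$ with each $(\ell_i, \ell_{i+1})$ nonempty. If $r$ translates of $U_n$ cover $U_1$ then one of them contains two of these leaves, and hence some $[\ell_i, \ell_{i+1}]$. By Lemma~\ref{lem:NoSqueeze} this happens for only finitely many $n$. In particular, single leaves have length zero.

Suppose that an interval $I$ is the disjoint union of intervals $I'$ and $I''$. Among the members of a cover of $I$ that meet both pieces, the traces on $I'$ are nested, and so are the traces on $I''$. So a minimal cover has at most two such members, and
\[ \nu_n(I) \leq \nu_n(I') + \nu_n(I'') \leq \nu_n(I) + 2. \]
Additivity follows. If $(\ell, m)$ is nonempty then some number $r$ of its translates cover $U_1$, and its length is at least $1/r$.

Finally, for any $r$ we can find $r$ distinct translates $k_i \ell_0$ in $U_1$. For large $n$ the $k_i U_n$ are disjoint subintervals of $U_1$, so $r\lambda(U_n) \leq 1$.
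\end{proof}

\begin{proposition}\label{prop:Real}
If every fan is nowhere dense then $G$ has an action as in Theorem~\ref{thm:Tree}(2).
\end{proposition}
\begin{proof}
Set $d(\ell, m) = \lambda([\ell, m])$. By Lemma~\ref{lem:Length}, $d(\ell, m) = 0$ exactly when $(\ell, m)$ is empty.

{\bf The four-point condition:}
Fix four leaves. Every other leaf partitions them according to the side on which they lie. The leaves that induce a given nontrivial partition $\sigma$ form an interval $I_\sigma$, and the distance between two of our four leaves is the sum of $\lambda(I_\sigma)$ over the partitions that separate them. Since leaves do not cross, at most one of the three partitions into two pairs can occur. So the six distances are realized by four points in a metric tree.

In particular $d$ is a $G$-invariant pseudometric. Let $T$ be the associated metric space. The map $\Lambda \to T$ is continuous, since the translates of $U_n$ form an open cover of $\Lambda$ by sets of diameter at most $\lambda(U_n)$.

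{\bf Geodesics:}
The function $d(\ell, \cdot)$ is continuous and monotone on the compact ordered set $[\ell, m]$, and takes equal values on adjacent leaves. Its image is therefore all of $[0, d(\ell, m)]$. By additivity, $[\ell, m]$ maps onto a geodesic segment in $T$. A geodesic space that satisfies the four-point condition is an $\bR$-tree.

{\bf Fixed points:}
The preimage of a global fixed point would be a nonempty closed invariant subset of $\Lambda$, hence all of $\Lambda$. This is impossible since $\lambda(U_1) = 1$.

Suppose that $g$ fixes pointwise the image of $[\ell, m]$, where $d(\ell, m) > 0$. Then $[\ell, m]$ is uncountable, so infinitely many of its leaves are approached from both sides. Such a leaf is at positive distance from every other leaf of $\Lambda$, so it is preserved by $g$. Hence $g^2$ has infinitely many fixed points and is trivial. A nontrivial orientation-preserving involution of the circle has no fixed points, and any two chords that it preserves are linked. So $g$ is trivial.
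\end{proof}

Theorem~\ref{thm:Tree} follows from Propositions~\ref{prop:Simplicial} and \ref{prop:Real}.

\section{Examples}\label{sec:Examples}
We now show that the Splitting Theorem is sharp. We will use the fact that the inverse limit of a sequence of circles under continuous monotone maps of degree one is a circle. This follows from \cite{Brown}, since such maps are uniform limits of homeomorphisms.

\subsection{Four fixed points}
\begin{example}
Let $G$ be the preimage in $SL(2, \bR)$ of a cocompact triangle group, acting on the circle of rays in $\bR^2$. This action is minimal and each nontrivial element has zero or four fixed points. Since four occurs, $G$ is not conjugate into $\PSL$. It has a finite generating set whose elements and pairwise products have finite order, so it fixes a point in any tree on which it acts \cite{Serre} and does not split.
\end{example}

\subsection{Infinitely generated groups}
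The next group is a direct limit in the spirit of Dunwoody's groups acting on protrees \cite{Dunwoody}.

\begin{proposition}
There is a countable minimal subgroup of $\Homeo(S^1)$ with at most two fixed points that is not conjugate into $\PSL$ and does not split over any subgroup.
\end{proposition}
\begin{proof}
Write $\Gamma = PSL(2, \bZ) = \langle s \rangle * \langle t \rangle$ with $s^2 = t^3 = 1$, and define $\phi: \Gamma \to \Gamma$ by
\[ \phi(s) = s, \qquad \phi(t) = (ts) t (ts)^{-1}. \]
A pair of rotations of $\bH^2$ with given angles is determined up to conjugacy by the distance between their centers. The element $st$ is parabolic, while $\phi(st) = ststst^{-1}$ is hyperbolic. So $\phi$ is the faithful Fuchsian representation obtained by opening the cusp of the modular orbifold into a funnel. Collapsing the gaps of its limit set gives a continuous monotone map $\pi: S^1 \to S^1$ with $\pi \phi(g) = g \pi$ for all $g \in \Gamma$.

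Let $G$ be the direct limit of copies $\Gamma_i = \langle s, t_i \rangle$ of $\Gamma$ under $\phi$, and let $X$ be the inverse limit of copies of $S^1$ under $\pi$. Then $G$ acts on the circle $X$, with $g \in \Gamma_i$ acting on the $j$th coordinate by $\phi^{j-i}(g)$ for $j \geq i$. A nontrivial element has at most two fixed points in each of these coordinates, and hence in $X$. It has at least one unless its order is two or three. The action is minimal because $\Gamma_j$ is minimal on the $j$th coordinate.

Let $G$ act on a simplicial tree without inversions, and let $D_i$ be the distance between the fixed sets of $s$ and $t_i$. These elements have prime order. So if $D_i > 0$, the translates of the segment between their fixed sets form a copy of the Bass--Serre tree of $\Gamma_i$ with edges of length $D_i$. In all cases, a cyclically reduced word with $2r$ syllables in $s$ and $t_i$ has translation length $2rD_i$. Applying this to $st_i$, which has two syllables in $\Gamma_i$ and six in $\Gamma_{i+1}$, we get $D_i = 3D_{i+1}$. The $D_i$ are integers, so they all vanish and every element of $G$ fixes a vertex. Hence $G$ does not split.

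Suppose that $G$ were conjugate into $\PSL$. It would not be dense, since its elliptic elements have order at most three, so it would be discrete. Since $\phi$ is not surjective, $G$ is not finitely generated and cannot be cocompact. It would then be a free product of cyclic groups, and would split.
\end{proof}

\subsection{HNN extensions}
Our last example is an HNN version of the construction of Kova\v{c}evi\'c \cite{Kovacevic} and Carnevale \cite{Carnevale_amalgam}.

\begin{proposition}
There is a finitely presented minimal subgroup of $\Homeo(S^1)$ with at most two fixed points that is not conjugate into $\PSL$ and is not a nontrivial amalgamated product over an abelian subgroup.
\end{proposition}
\begin{proof}
The group of the hyperbolic knot $5_2$ lies in $PSL(2, k)$ for a cubic field $k$ (see \cite{Maclachlan_Reid}, Chapter 4). Let $H$ be the kernel of a map from this group onto a finite nonabelian group. The corresponding cover $N$ has at least two cusps. A real embedding of $k$ realizes $H$ as a subgroup of $\PSL$, which is dense because it contains $\bZ^2$ and is not virtually solvable. Two of the cusps give points $x_1, x_2 \in \bR P^1$ in distinct orbits, whose stabilizers $C_1, C_2 \cong \bZ^2$ consist of parabolic elements and the identity.

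Let $G$ be an HNN extension of $H$ with a stable letter $\tau$ such that $\tau C_1 \tau^{-1} = C_2$, and let $T$ be its Bass--Serre tree. Each vertex $v$ carries a copy $S_v$ of $\bR P^1$, and the edges at $v$ correspond to the points of $Hx_1 \cup Hx_2$ in this copy, which we call \emph{marked}. A nontrivial element that fixes an edge acts parabolically on the two adjacent circles, so it fixes no other edge. In particular, each $C_i$ is its own normalizer.

{\bf The action:}
For a finite subtree $Y$, let $S_Y$ be the oriented connected sum of the circles $S_v$, $v \in Y$, at the marked points corresponding to edges of $Y$. Each such edge gives two \emph{junction points}. For $Y \subset Y'$ there is a monotone map $S_{Y'} \to S_Y$ that collapses each new branch to a marked point. The inverse limit is a circle $X$ on which $G$ acts. Its points are the unmarked points of the $S_v$, the junction points, and the ends of $T$.

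A hyperbolic isometry of $T$ fixes only the two ends of its axis. A nontrivial element that fixes an edge fixes only its two junction points. Any other nontrivial element fixes a single vertex $v$, and at most two points of $S_v$. So $G$ has at most two fixed points.

A nonempty closed invariant subset of $X$ projects onto each $S_v$, so it contains all of the unmarked points, which are dense. Hence $G$ is minimal. On the other hand $H$ is not minimal on $X$, since $X \to S_v$ is not injective. As every copy of $H$ in $\PSL$ is dense, $G$ is not conjugate into $\PSL$.

{\bf Amalgams:}
Let $G$ act on the Bass--Serre tree of a nontrivial amalgam over an abelian subgroup. The subgroup $H$ fixes a vertex $v$. Otherwise $N$ would contain an essential surface with abelian fundamental group (\cite{Culler_Shalen}, Section 2.3), whereas a hyperbolic manifold of finite volume has no essential spheres, discs, annuli, or tori. Since there is no global fixed point, $\tau v \neq v$.

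The groups $C_1$ and $C_2$ fix the segments from $v$ to $\tau^{-1}v$ and to $\tau v$ respectively. The stabilizers of the initial edges of these segments are abelian, so they are exactly $C_1$ and $C_2$. In an amalgam the stabilizer $G_v$ is transitive on the edges at $v$, so $g C_2 g^{-1} = C_1$ for some $g \in G_v$. Then $\tau g$ normalizes $C_2$ and lies in $C_2 \subset G_v$. Hence $\tau$ fixes $v$, a contradiction.
\end{proof}

\end{document}
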